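\documentclass{article}

\title{The Green--Tao--Ziegler theorem over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{microtype}
\usepackage{indentfirst}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\dens}{dens}

\begin{document}

\maketitle

\begin{abstract}
We prove the Green--Tao--Ziegler theorem on linear equations in primes for the ring $\F_q[t]$, with no condition on $q$. Let $\Lambda$ be the von Mangoldt function of $\F_q[t]$, and let $\psi_1,\ldots,\psi_m$ be nonconstant affine-linear forms in $D$ variables over $\F_q[t]$, no two of which have proportional linear parts. We show that
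\[
\lim_{n\to\infty}\frac{1}{q^{nD}}\sum_{\deg x_1,\ldots,\deg x_D<n}\ \prod_{i=1}^m\Lambda(\psi_i(x))=\prod_{\varpi}\beta_\varpi ,
\]
where $\beta_\varpi$ is the local density at the irreducible polynomial $\varpi$. The main step is the estimate
\[
\Bigl|\frac1{q^n}\sum_{\substack{f\ \mathrm{monic}\\ \deg f=n}}\mu(f)e^{2\pi i\phi(f)}\Bigr|\le Cq^{-cn^{2/(k+1)!}},
\]
which holds for every polynomial phase $\phi$ of degree at most $k$, classical or not, with $C,c>0$ depending only on $k$ and $q$. The degree may exceed the characteristic. The proof combines the rescaling idea behind the $\varepsilon$-free Weyl estimate of L\^e and Lott with a structure theorem for dense varieties over finite fields.
\end{abstract}

\tableofcontents

\section{Introduction}

The theorem of Green, Tao and Ziegler on linear equations in primes is one of the central results of additive number theory. Say that a system of linear forms has \emph{finite complexity} if none of the forms is zero and no two are proportional. One version of the theorem reads as follows.

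\begin{thm}[Green--Tao--Ziegler]
Let $\psi_1,\ldots,\psi_m:\Z^D\to\Z$ be affine-linear forms whose linear parts have finite complexity. Then
\[
\sum_{x\in\Z^D\cap[-N,N]^D}\ \prod_{i=1}^m\Lambda(\psi_i(x))=\beta_\infty\prod_{p}\beta_p+o(N^D),
\]
where $\beta_\infty$ is the volume of the part of $[-N,N]^D$ on which all the forms are positive, and $\beta_p$ is the local density at $p$.
\end{thm}

Its proof rests on a transference principle \cite{GT10}, an inverse theorem for the Gowers norms \cite{GTZ}, and the orthogonality of the M\"obius function to nilsequences \cite{GT12}.

We prove the corresponding theorem over $\cO=\F_q[t]$ for every power $q$ of every prime $p$. Let $G_n$ be the set of polynomials of degree less than $n$, and let $M_n$ be the set of monic polynomials of degree $n$. The letter $\varpi$ always denotes a monic irreducible polynomial, and $|\varpi|=q^{\deg\varpi}$. Put $\Lambda(f)=\deg\varpi$ if $f=c\varpi^j$ with $c\in\F_q^\times$ and $j\ge1$, and put $\Lambda(f)=0$ otherwise. Let $\mu$ be the M\"obius function, with $\mu(cf)=\mu(f)$ and $\mu(0)=0$. For affine-linear forms $\psi_1,\ldots,\psi_m$ on $\cO^D$, the local densities are
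\[
\beta_\varpi:=\Bigl(1-\frac1{|\varpi|}\Bigr)^{-m}\,
\frac{\#\{x\in(\cO/\varpi)^D:\ \varpi\nmid\psi_1(x)\cdots\psi_m(x)\}}{|\varpi|^D}.
\]

\begin{thm}\label{main}
Let $q$ be any prime power, let $L_1,\ldots,L_m$ be linear forms on $\cO^D$ of finite complexity, and let $B\ge0$ be an integer. For $c_1,\ldots,c_m\in G_{n+B}$ write $\psi_i=L_i+c_i$. Then the following hold as $n\to\infty$, uniformly in $c_1,\ldots,c_m$.
\begin{enumerate}[label=(\arabic*)]
\item We have
\[
\frac1{q^{nD}}\sum_{x\in G_n^D}\prod_{i=1}^m\Lambda(\psi_i(x))=\prod_\varpi\beta_\varpi+o(1).
\]
\item We have
\[
\frac1{q^{nD}}\sum_{x\in G_n^D}\prod_{i=1}^m\mu(\psi_i(x))=o(1).
\]
\item For every fixed $s\ge2$, the Gowers norm $\|\mu\|_{U^s(G_n)}$ is $o(1)$.
\end{enumerate}
\end{thm}

Since the constant terms may grow with $n$, conclusion (1) covers Goldbach-type equations and allows the variables to be restricted to monic polynomials. For another example, fix $j$ and consider the pairs $(f,g)$ for which $f+ag$ is irreducible for every $a\in G_j$. L\^e \cite{Le} proved that such configurations exist with $g\neq0$. Conclusion (1) counts them asymptotically over every finite field, including $\F_2$.

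Over $\F_p$ the role of nilsequences is played by \emph{polynomial phases}. A function $\phi:\cO\to\R/\Z$ is a phase of degree at most $k$ if all its $(k+1)$-fold differences vanish. Examples are $\phi=P/p$, where $P$ is a polynomial of degree at most $k$ in the $\F_p$-coordinates of $f$. When $k\ge p$ there are further, non-classical, phases, and the inverse theory of the Gowers norms requires them \cite{TZ}. We deduce Theorem \ref{main} from the following estimate, in which $e(\theta)=\exp(2\pi i\theta)$.

\begin{thm}\label{mobius}
Let $q$ be any prime power and let $k\ge1$. There are constants $C,c>0$, depending only on $k$ and $q$, such that every phase $\phi:\cO\to\R/\Z$ of degree at most $k$ satisfies
\[
\Bigl|\frac1{q^n}\sum_{f\in M_n}\mu(f)e(\phi(f))\Bigr|\le Cq^{-cn^{2/(k+1)!}}\qquad(n\ge0).
\]
\end{thm}

The circle method has been applied to irreducible polynomials since the work of Hayes \cite{Hayes}, and it treats systems of complexity one. Bienvenu and L\^e \cite{BL} bounded the correlation of $\mu$ with linear phases, and with quadratic phases in odd characteristic. The closest earlier work is that of Meilin \cite{Meilin}. It proves that $\mu$ is orthogonal to polynomial phases of higher degree, and it counts irreducible solutions of linear equations, provided that the characteristic is large in terms of the degree or the complexity. Geometric methods reach some systems of infinite complexity, but they require $q$ to tend to infinity \cite{BS} or to be large compared with $p$ \cite{SS}. As far as we know, Theorems \ref{main} and \ref{mobius} are the first results of their kind in which both the field and the complexity are arbitrary. We obtain no rate of convergence in Theorem \ref{main}, and no power saving in Theorem \ref{mobius} for $k\ge2$.

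Our starting point is an idea from the work of L\^e and Lott \cite{LL} on Bourgain's ergodic theorem over function fields. The small-characteristic Weyl estimate of L\^e--Liu--Wooley \cite{LLW} has a loss that grows with the length of the sum. L\^e and Lott remove this loss by cutting the sum into blocks whose length is proportional to the saving being sought, and applying the lossy estimate on one block \cite[Proposition B.1 and the remark after it]{LL}. We do the same to one variable of a bilinear sum. On a block of that length, elementary linear algebra can replace the differencing that fails in small characteristic.

\section{Acknowledgments}

Several parts of the argument adapt the work of others. Sections \ref{sec:gowers} and \ref{sec:transfer} and Appendix \ref{app:sieve} follow the method of Green and Tao \cite{GT10}. L\^e \cite{Le} carried their sieve majorant over to $\F_q[t]$, and our arrangement of the Cauchy--Schwarz argument follows Conlon--Fox--Zhao \cite{CFZ}. The use of Vaughan's identity with an induction on the degree is the scheme of \cite{BL,Meilin}. Identity \eqref{BV} is due to Bogdanov and Viola \cite{BV}. Appendix \ref{app:variety} is modelled on a theorem of Mili\'cevi\'c \cite{Mil} for multilinear varieties, and its completion of cubes is the self-correction argument of \cite{GT09}. The new part of the proof is in Sections \ref{sec:short} and \ref{sec:long}, together with the extension of Mili\'cevi\'c's theorem to general polynomials.

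\section{Notation}

The following conventions are in force throughout.
\begin{itemize}
\item $\E$ denotes an average over a finite set, and $\dens A$ is the density of $A$ in the ambient finite set. Divisors are monic, and $\tau$ is the divisor function. For $f\ne0$ we have $|f|=q^{\deg f}$ and $\Lambda(f)=-\sum_{d\mid f}\mu(d)\deg d$.

\item Let $V$ be a vector space over $\F_p$. For $\phi:V\to\R/\Z$ put $\partial_h\phi(x)=\phi(x+h)-\phi(x)$. Then $\phi$ is a phase of degree at most $k$ precisely when
\begin{equation}\label{cube}
\sum_{\omega\in\{0,1\}^{k+1}}(-1)^{|\omega|}\phi(x+\omega_0h_0+\cdots+\omega_kh_k)=0\qquad(x,h_0,\ldots,h_k\in V),
\end{equation}
where $|\omega|=\sum_i\omega_i$. In that case
\[
\partial^k\phi(h_1,\ldots,h_k):=\partial_{h_1}\cdots\partial_{h_k}\phi(x)
\]
does not depend on $x$. It is additive in each $h_i$, so it takes values in $\frac1p\Z/\Z\cong\F_p$. It vanishes identically exactly when $\phi$ has degree less than $k$.

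\item Composition with an affine map does not raise the degree of a phase. In particular, a phase on a subspace extends to the whole space by means of a projection. For a phase $\phi$ on $\cO$ and $x\in\cO$ we write
\[
\phi_x(y):=\phi(xy).
\]

\item A \emph{polynomial} on a finite-dimensional affine space over $\F_p$ is an $\F_p$-valued function given by a polynomial in the coordinates. We use Warning's second theorem \cite{War}: if polynomials whose degrees add up to at most $E$ have a common zero, then their common zeros have density at least $p^{-E}$.

\item For finite $V$ and $s\ge2$, the Gowers norm of $F:V\to\mathbb C$ is defined by
\[
\|F\|_{U^s(V)}^{2^s}:=\E_{x,h_1,\ldots,h_s\in V}\ \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}F(x+\omega\cdot h),
\]
where $\mathcal C$ is complex conjugation. If different functions $F_\omega$ are placed at the vertices, the average is at most $\prod_\omega\|F_\omega\|_{U^s}$ in modulus. This is the Gowers--Cauchy--Schwarz inequality. For a phase $\phi$ of degree less than $s$ we have $\|Fe(\phi)\|_{U^s}=\|F\|_{U^s}$ and $|\E Fe(\phi)|\le\|F\|_{U^s}$.

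\item In Sections \ref{sec:gowers} and \ref{sec:transfer} and Appendix \ref{app:sieve} there are two large integer parameters, $w$ and $N$. We put
\[
W:=\prod_{\deg\varpi\le w}\varpi,\qquad \delta_W:=\prod_{\deg\varpi\le w}\Bigl(1-\frac1{|\varpi|}\Bigr).
\]
The letters $b,b_i$ denote elements of $G_{\deg W}$ coprime to $W$. In those sections $o(1)$ is a quantity $E$ with $\lim_{w\to\infty}\limsup_{N\to\infty}|E|=0$, uniformly in the residues $b_i$, the constant terms of the forms, and any functions or phases involved.

\item Implied constants may depend on $q$, on $k$ and $s$, on the linear parts of the forms, and on $B$. They do not depend on $w$ unless this is indicated.
\end{itemize}

\section{Sketch of proof}

The deduction of Theorem \ref{main} from Theorem \ref{mobius} runs along the lines of \cite{GT10}, with the inverse theorem of Tao and Ziegler \cite{TZ} in place of \cite{GTZ}. We therefore describe only the proof of Theorem \ref{mobius}.

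Suppose that $\mu$ has correlation $q^{-\eta}$ with a phase $\phi$ of degree $k$. Our aim is to show that $\phi$ correlates with a phase of lower degree, after which we can induct on $k$. Let $\rho(\phi)$ be minus the logarithm of the largest such correlation. This quantity is subadditive and depends only on $T=\partial^k\phi$. Vaughan's identity gives a phase $\theta$ and a set $A$ of density $q^{-r}$, with $r\ll\eta+\log n$, such that
\[
\rho(\phi_x-\theta)\le r\qquad(x\in A).
\]

The top derivative of $\phi_x$ is $T(xy_1,\ldots,xy_k)$. In large characteristic one would now difference $k$ times in $x$. In small characteristic this can erase everything. For example, let $p=k=2$ and $T(y_1,y_2)=\xi(y_1y_2)$, with $\xi$ a linear functional on $\cO$. Then $T(xy_1,xy_2)=\xi(x^2y_1y_2)$ is additive in $x$, and its second differences vanish.

We use linear algebra instead. The top derivative of $\phi_x$ is a polynomial of degree at most $k$ in $x$. Hence the bound on $\rho(\phi_x-\theta)$ spreads from $A$ to the smallest variety of degree $k$ that contains $A$. The price is a factor equal to the dimension of the space of polynomials, about $n^k$, which is far too much. Following \cite{LL}, we first confine $x$ to a block of dimension $O(r)$. The price then drops to $O(r^k)$.

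What we gain is that a dense variety, unlike an arbitrary dense set, contains a subvariety cut out by $O(r)$ equations. By Warning's theorem it therefore contains a pattern
\[
\{x_0+\xi h:\xi\in\Xi\},\qquad h\ne0,\quad\deg h\ll r,
\]
for any prescribed bounded set $\Xi$ of polynomials of suitable degree.

Two applications of \eqref{cube} finish the argument. The first removes the base point $x_0$, and shows that $\rho$ is small on many subspaces of the form $Qh\Pi\, G_j$. The second uses the Chinese remainder theorem to remove the factors $\Pi$, one irreducible at a time. This leaves a subspace of codimension $O(r)$ in $G_n$, and we conclude that $\rho(\phi)\ll r^{k+1}$. At no point do we divide by an integer.

\section{Reduction to a Gowers norm estimate}\label{sec:gowers}

Let $\Lambda'(f)=\Lambda(f)$ if $f$ is irreducible of degree greater than $N/2$, and let $\Lambda'(f)=0$ otherwise. Define
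\[
\Lambda_b(f):=\delta_W\Lambda'(Wf+b)\qquad(f\in G_N).
\]
The following majorant is constructed in Appendix \ref{app:sieve}.

\begin{prop}\label{majorant}
Let $m_0\ge1$. There are a constant $C=C(m_0)\geq1$ and functions $\nu_b:\cO\to[\frac12,\infty)$, depending on $N$ and $w$, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item If $N\ge\deg W$, then $\Lambda_b+1\le C\nu_b$ on $G_N$.
\item For every fixed system $L_1,\ldots,L_m$ of finite complexity in $D$ variables with $m\le m_0$, every fixed $B\ge0$, and all $c_i\in\cO$,
\[
\E_{x\in G_{N-B}^D}\ \prod_{i=1}^m\nu_{b_i}(L_i(x)+c_i)=1+o(1).
\]
\end{enumerate}
\end{prop}

Linear patterns in functions bounded by this majorant are controlled by a Gowers norm.

\begin{lem}\label{vonneumann}
Fix a system $L_1,\ldots,L_m$ of finite complexity and $B\ge0$, and take $m_0\ge(m+2)2^{m+1}$. Suppose that each $\psi_i=L_i+c_i$ maps $G_{N-B}^D$ into $G_N$, and that $F_i:G_N\to\R$ satisfies $|F_i|\le\nu_{b_i}$. Then
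\[
\Bigl|\E_{x\in G_{N-B}^D}\prod_{i=1}^mF_i(\psi_i(x))\Bigr|\ll\min_i\|F_i\|_{U^{m+1}(G_N)}+o(1).
\]
\end{lem}

\begin{proof}
Adjoin two new variables, use each as a new form, and attach to it the constant function $\frac12$. There are now $s+1$ forms, where $s=m+1\ge2$. Relabel them $\psi_0,\ldots,\psi_s$, so that the minimum in the statement is attained by $F_0$.

A vector space over $\F_q(t)$ is not a finite union of proper subspaces. We can therefore choose vectors $v_0,\ldots,v_s$ over $\cO$ such that $a_{ij}:=L_i(v_j)$ vanishes exactly when $i=j$. Choose a constant $B_1\geq B$ so that, with $H=G_{N-B_1}$, each $Hv_j$ lies in the range of $x$. For fixed $x$ and $y\in H^{s+1}$ put
\[
\widetilde F_i(y):=F_i\Bigl(\psi_i(x)+\sum_{j\ne i}a_{ij}y_j\Bigr),
\]
and define $\widetilde\nu_i$ in the same way from $\nu_{b_i}$. Since the range of $x$ is a group, it suffices to bound $I_0:=\E_y\prod_i\widetilde F_i(y)$ uniformly in $x$.

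Give each variable $y_j$ two copies $y_j^0,y_j^1$. The $(s+1)2^s$ forms $\sum_{j\ne i}a_{ij}y_j^{\omega_j}$ involve distinct nonempty sets of variables, so they have finite complexity. By Proposition \ref{majorant},
\begin{equation}\label{lfc}
\text{every product of the corresponding weights $\widetilde\nu_i$, without repetition, has mean $1+o(1)$.}
\end{equation}
For $0\le j\le s$ and $\omega\in\{0,1\}^j$, let $y^\omega$ be obtained from $y$ by replacing $y_l$ with $y_l^{\omega_l}$ for $1\le l\le j$. Set
\[
I_j:=\E\ \prod_{\omega\in\{0,1\}^j}\Bigl(\widetilde F_0(y^\omega)\prod_{i>j}\widetilde F_i(y^\omega)\Bigr)\prod_{i=1}^j\ \prod_{\substack{\omega\in\{0,1\}^j\\ \omega_i=0}}\widetilde\nu_i(y^\omega).
\]
The factors $\widetilde F_{j+1}(y^\omega)$ do not involve $y_{j+1}$. Bound them by $\widetilde\nu_{j+1}(y^\omega)$ and apply the Cauchy--Schwarz inequality with these weights, keeping the average over $y_{j+1}$ inside the square. By \eqref{lfc} this gives $|I_j|^2\le(1+o(1))I_{j+1}$. Hence $|I_0|^{2^s}\le(1+o(1))I_s$.

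We have $I_s=\E\,\mathcal W\prod_{\omega\in\{0,1\}^s}\widetilde F_0(y^\omega)$, where $\mathcal W$ is the average over $y_0$ of the product of the weights in $I_s$. Expanding the square and using \eqref{lfc}, we find that
\[
\E\,(\mathcal W-1)^2\prod_{\omega\in\{0,1\}^s}\widetilde\nu_0(y^\omega)=o(1).
\]
One more use of the Cauchy--Schwarz inequality shows that $\mathcal W$ may be replaced by $1$ at a cost of $o(1)$. What remains is
\[
\E_{z\in\psi_0(x)+H_0}\ \E_{h_1\in H_1,\ldots,h_s\in H_s}\ \prod_{\omega\in\{0,1\}^s}F_0(z+\omega\cdot h),
\]
where $H_j=a_{0j}H$ for $j\ge1$ and $H_0=H_1+\cdots+H_s$. These subgroups have bounded index in $G_N$. Expand the indicator functions of $\psi_0(x)+H_0,H_1,\ldots,H_s$ into boundedly many characters of $G_N$, and write each character $\chi(h_j)$ as $\chi(z+h_j)\overline{\chi(z)}$. The Gowers--Cauchy--Schwarz inequality then bounds the average by $O(\|F_0\|_{U^s}^{2^s})$.
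\end{proof}

Conclusion (1) of Theorem \ref{main} now reduces to the following.

\begin{prop}\label{gowers}
For every fixed $s\ge2$ we have $\|\Lambda_b-1\|_{U^s(G_N)}=o(1)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(1) assuming Proposition \ref{gowers}]
Enlarge $B$ so that it bounds the degrees of the coefficients of the $L_i$, and put $N=n+B-\deg W$. The functions $\Lambda$ and $\Lambda'$ differ at $O(nq^{n/2})$ points of $G_{n+B}$. Each $\psi_i$ takes a given value for a proportion at most $q^{-n}$ of all $x$. We may therefore replace $\Lambda$ by $\Lambda'$.

Write $x=Wx'+a$ with $x'\in G_{N-B}^D$ and $a\in G_{\deg W}^D$. If some $\psi_i(a)$ has a common factor with $W$, then $\Lambda'(\psi_i(x))=0$ once $N>2w$. Otherwise write $\psi_i(a)=Wc_i'+b_i$, where $c_i'\in G_N$. Then
\[
\prod_{i=1}^m\Lambda'(\psi_i(x))=\delta_W^{-m}\prod_{i=1}^m\Lambda_{b_i}(L_i(x')+c_i').
\]
Split each $\Lambda_{b_i}$ as $1+(\Lambda_{b_i}-1)$. By Proposition \ref{majorant}(1), Lemma \ref{vonneumann} and Proposition \ref{gowers}, the last product has mean $1+o(1)$ over $x'$. Averaging over $a$ and using the Chinese remainder theorem, we obtain
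\[
\E_{x\in G_n^D}\prod_{i=1}^m\Lambda'(\psi_i(x))=(1+o(1))\prod_{\deg\varpi\le w}\beta_\varpi .
\]
For all but finitely many $\varpi$, the forms $L_i$ have finite complexity modulo $\varpi$. Inclusion-exclusion then gives $\beta_\varpi=1+O(|\varpi|^{-2})$, uniformly in the $c_i$. So the partial products are bounded and converge uniformly. Neither side of conclusion (1) depends on $w$, and the proof is complete.
\end{proof}

\section{A transference argument}\label{sec:transfer}

We quote two results.

\begin{thm}[Tao--Ziegler \cite{TZ}]\label{inverse}
For every prime $p$, every $s\ge2$ and every $\delta>0$ there is an $\epsilon>0$ with the following property. If $V$ is a finite vector space over $\F_p$ and $F:V\to\mathbb C$ satisfies $|F|\le1$ and $\|F\|_{U^s(V)}\ge\delta$, then $|\E Fe(\phi)|\ge\epsilon$ for some phase $\phi$ of degree less than $s$.
\end{thm}

\begin{thm}[Dodos--Kanellopoulos {\cite[Section 4]{DK}}]\label{densemodel}
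For every $s\ge2$ and every $\epsilon>0$ there is a $\delta>0$ with the following property. Let $V$ be a finite abelian group, and let $0\le F\le\nu$ be functions on $V$ with $\|\nu-1\|_{U^{2s}(V)}\le\delta$. Then there is a function $F':V\to[0,1]$ with $\|F-F'\|_{U^s(V)}\le\epsilon$.
\end{thm}

Let $\varepsilon_k(n)$ be the supremum of $|\E_{f\in M_n}\mu(f)e(\phi(f))|$ over all phases $\phi$ of degree at most $k$. Theorem \ref{mobius} implies that $\varepsilon_k(n)$ decays faster than any power of $n$, and this is all that we use here.

\begin{proof}[Proof of Theorem \ref{main}(2) and (3) assuming Theorem \ref{mobius}]
Sort the elements of $G_n$ by degree and leading coefficient. For every phase $\phi$ of degree less than $s$ this gives
\[
\Bigl|\E_{f\in G_n}\mu(f)e(\phi(f))\Bigr|\ll\sum_{j<n}q^{j-n}\varepsilon_{s-1}(j),
\]
which tends to zero. Conclusion (3) follows from Theorem \ref{inverse}. For conclusion (2), enlarge $B$ as before and apply Lemma \ref{vonneumann} with $N=n+B$ and $F_i=\mu/2$.
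\end{proof}

\begin{proof}[Proof of Proposition \ref{gowers} assuming Theorem \ref{mobius}]
We first show that
\begin{equation}\label{weak}
\E_{f\in G_N}(\Lambda_b(f)-1)e(\phi(f))=o(1)
\end{equation}
for all phases $\phi$ of degree less than $s$. As above, we may replace $\Lambda'$ by $\Lambda$. Let $\chi_0:\R\to[0,1]$ be smooth, supported in $[-1,1]$, and equal to $1$ on $[-\frac12,\frac12]$. Put $R=N/2^{s+2}$. Then
\[
\delta_W\Lambda(Wf+b)=\sigma_b(f)-\delta_W\sum_{d\mid Wf+b}\mu(d)\deg d\,\bigl(1-\chi_0(\deg d/R)\bigr),
\]
where $\sigma_b$ is the weight of Proposition \ref{GY} with $m_0=2^s$, $a=1$ and $\chi(u)=-u\chi_0(u)$. The forms $x+\omega\cdot h$, $\omega\in\{0,1\}^s$, have finite complexity, and $-\chi'(0)=1$. Expanding the norm and applying Proposition \ref{GY} gives $\|\sigma_b-1\|_{U^s}=o(1)$. So \eqref{weak} holds for $\sigma_b$.

It remains to treat the divisors of a given degree $j$, with $R/2\le j<N':=N+\deg W$. The quotient on division by $W$ is a linear function of the dividend. Hence $\phi(f)$ is a phase of degree less than $s$ in the variable $Wf+b$. The congruence to $b$ modulo $W$ is detected by an average of phases of degree one. Writing $Wf+b=dy$, we see that
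\[
\Bigl|\E_{f\in G_N}e(\phi(f))\sum_{\substack{d\in M_j\\ d\mid Wf+b}}\mu(d)\Bigr|
\le q^{-N}\sup_{\deg\phi'<s}\ \sum_{y\in G_{N'-j}}\Bigl|\sum_{d\in M_j}\mu(d)e(\phi'_y(d))\Bigr|
\le|W|\,\varepsilon_{s-1}(j).
\]
The total contribution is at most $|W|(N')^2\max_{j\ge R/2}\varepsilon_{s-1}(j)$. This tends to zero as $N\to\infty$ with $w$ fixed, which proves \eqref{weak}.

Now take $\nu_b$ and $C$ from Proposition \ref{majorant} with $m_0=2^{2s}$. Then $\|\nu_b-1\|_{U^{2s}}=o(1)$. Theorem \ref{densemodel}, applied to $\Lambda_b/C$, gives a function $F':G_N\to[0,C]$ with $\|\Lambda_b-F'\|_{U^s}=o(1)$. It follows that \eqref{weak} also holds with $F'$ in place of $\Lambda_b$. Since $|F'-1|\le C$, Theorem \ref{inverse} shows that $\|F'-1\|_{U^s}=o(1)$. The triangle inequality completes the proof.
\end{proof}

\section{Reduction to a bilinear estimate}\label{sec:bilinear}

It remains to prove Theorem \ref{mobius}. From now on $k\ge2$ is fixed, and phases have degree at most $k$ unless we say otherwise. For a phase $\phi$ on a finite vector space $V$ over $\F_p$, define
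\[
\rho(\phi;V):=-\log_q\ \max_{\deg\phi'<k}\Bigl|\E_{v\in V}e(\phi(v)+\phi'(v))\Bigr|.
\]
The maximum exists because there are only finitely many $\phi'$ up to constants.

\begin{lem}\label{rho}
The following hold.
\begin{enumerate}[label=(\arabic*)]
\item The quantity $\rho(\phi;V)$ depends only on $\partial^k\phi$. In particular, it is unchanged when $\phi$ is translated.
\item $\rho(\phi\pm\theta;V)\le\rho(\phi;V)+\rho(\theta;V)$ for all phases $\phi$ and $\theta$.
\item $\rho(\phi\circ S;V')\le\rho(\phi;V)$ for every linear map $S:V'\to V$.
\item $\rho(\phi;V)\le\rho(\phi;V')+\log_q[V:V']$ for every subspace $V'\subseteq V$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear, and so is the equality $\rho(-\theta;V)=\rho(\theta;V)$. For (2) and (3), add phases of lower degree to $\phi$ and $\theta$ so that the maxima are attained by $\E e(\phi)$ and $\E e(\theta)$. Then
\[
\E_{z\in V}\E_{v\in V}e(\phi(v)+\theta(v+z))=\E e(\phi)\,\E e(\theta),
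\qquad
\E_{z\in V}\E_{v\in V'}e(\phi(Sv+z))=\E e(\phi).
\]
In each identity, choose $z$ to maximize the modulus of the inner average, and apply (1).

For (4), extend the optimal $\phi'$ from $V'$ to $V$. The function $\mathbf 1_{V'}e(\phi+\phi')$ has mean of modulus $q^{-\rho(\phi;V')}/[V:V']$ on $V$. Now $\mathbf 1_{V'}$ is an average of characters, and these have degree at most $1<k$.
\end{proof}

The heart of the paper is the following inverse theorem for bilinear sums. The bound in its conclusion does not involve the lengths $n_1$ and $n_2$.

\begin{prop}\label{key}
There is a constant $C_0=C_0(k,q)$ such that the following holds. Let $r\ge1$ and $C_0r\le n_1\le n_2$. Let $\phi$ and $\theta$ be phases on $\cO$, and suppose that there is a set $A\subseteq M_{n_1}$ with
\begin{equation}\label{hyp}
\dens A\ge q^{-r}\qquad\text{and}\qquad\rho(\phi_x-\theta;G_{n_2})\le r\quad\text{for all }x\in A.
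\end{equation}
Then $\rho(\phi;G_{n_1+n_2})\ll r^{k+1}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{mobius} assuming Proposition \ref{key}]
We use induction on $k$. Bienvenu and L\^e \cite[Theorem 1]{BL} proved that
\[
\sum_{f\in G_n}\mu(f)\chi(f)\ll_{q,\epsilon}q^{(3/4+\epsilon)n}
\]
uniformly over the additive characters $\chi$ of $\cO$. Since $M_n$ is a coset of $G_n$ in $G_{n+1}$, this gives $\varepsilon_1(n)\ll q^{-n/5}$, which is the case $k=1$.

Let $k\ge2$ and let $n$ be large. Suppose that $|\E_{f\in M_n}\mu(f)e(\phi(f))|=q^{-\eta}$. We claim that
\begin{equation}\label{claim}
\rho(\phi;G_n)\ll(\eta+\log n)^{k+1}.
\end{equation}
Write $\mu=\mu_1+\mu_2$, where $\mu_1$ is the restriction of $\mu$ to degrees at most $n/4$. On $M_n$ we have Vaughan's identity
\[
\mu=\mu_2*(\mu_2*1)-(\mu_1*\mu_1)*1,
\]
where $*$ is Dirichlet convolution on monic polynomials. Sorting the two factors by degree expresses our average as a sum of at most $2n$ terms of the form
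\[
\E_{x\in M_{n_1}}\E_{y\in M_{n_2}}\alpha(x)\beta(y)e(\phi(xy)),\qquad n_1+n_2=n,\quad n_1\le n_2,\quad|\alpha|,|\beta|\le\tau.
\]
In each term, either $\beta=1$ (type I) or $n_1>n/4$ (type II). One of the terms has modulus at least $q^{-\eta}/(2n)$. The mean of $\tau^2$ on $M_j$ is at most $\binom{j+3}{3}\le(j+1)^3$.

Apply the Cauchy--Schwarz inequality, once in type I and twice in type II. In type I put $\theta=0$. In type II put $\theta=\phi_{x'}$ for a suitable $x'\in M_{n_1}$. In both cases
\[
\E_{x\in M_{n_1}}\Bigl|\E_{y\in M_{n_2}}e(\phi_x(y)-\theta(y))\Bigr|^2\ge\delta:=q^{-4\eta}(2n)^{-4}(n+1)^{-12}.
\]
The squared modulus is at least $\delta/2$ on a set $A$ of density at least $\delta/2$. So \eqref{hyp} holds with
\[
r:=1+\log_q(2/\delta)\ll\eta+\log n.
\]
There are three cases.
\begin{itemize}
\item If $n_1\ge C_0r$, then \eqref{claim} follows from Proposition \ref{key}.
\item If $n_1<C_0r$ in type I, pick any $x\in A$. The subspace $xG_{n_2}$ has index $q^{n_1}$ in $G_n$. Lemma \ref{rho}(4) gives $\rho(\phi;G_n)\le r+n_1\ll r$.
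\item If $n_1<C_0r$ in type II, then $n\ll r$. Lemma \ref{rho}(4) with $V'=0$ gives $\rho(\phi;G_n)\le n\ll r$.
\end{itemize}
This proves \eqref{claim}.

By Lemma \ref{rho}(1), there is a phase $\phi'$ of degree less than $k$ for which $\kappa:=\E_{f\in M_n}e(\phi(f)+\phi'(f))$ has modulus $q^{-\rho(\phi;G_n)}$. For every $f\in M_n$,
\begin{equation}\label{BV}
\overline\kappa\,e(\phi(f))=\E_{h\in G_n}e\bigl(-\partial_h\phi(f)-\phi'(f+h)\bigr).
\end{equation}
Each phase on the right has degree less than $k$ in $f$. Multiplying by $\mu(f)$ and averaging, we obtain
\[
q^{-\eta-\rho(\phi;G_n)}\le\varepsilon_{k-1}(n).
\]
By \eqref{claim} and the induction hypothesis, $(\eta+\log n)^{k+1}\gg n^{2/k!}$. Hence $\eta\gg n^{2/(k+1)!}$ for large $n$. The remaining values of $n$ are absorbed into the constant $C$.
\end{proof}

\section{The short scale}\label{sec:short}

In this section we confine $x$ to a block of dimension $O(r)$ and find a pattern there. We need the following fact, which is proved in Appendix \ref{app:variety}.

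\begin{prop}\label{variety}
For every $k\ge0$ there is a constant $C_k$ such that the following holds. Let $V$ be a finite-dimensional affine space over $\F_p$. Let $Z\subseteq V$ be the common zero set of any number of polynomials of degree at most $k$. Let $A\subseteq Z$ have density at least $p^{-r}$ in $V$, where $r\ge1$. Then there are at most $C_kr$ polynomials of degree at most $k$ whose common zero set is contained in $Z$ and meets $A$.
\end{prop}

\begin{prop}\label{pattern}
For every $K\ge1$ there is a constant $C_1=C_1(k,q,K)$ such that the following holds. Assume \eqref{hyp} with $r\ge1$, and put $\ell=\lceil C_1r\rceil$. Let $\Xi\subset\cO$ be a set of at most $K$ elements such that $\xi G_\ell\subseteq G_{n_1}$ for all $\xi\in\Xi$. Then there are $x_0\in M_{n_1}$ and a nonzero $h\in G_\ell$ such that
\[
\rho(\phi_{x_0+\xi h}-\phi_{x_0};G_{n_2})\ll_Kr^{k+1}\qquad(\xi\in\Xi).
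\]
\end{prop}

\begin{proof}
Let $H=\sum_{\xi\in\Xi}\xi G_\ell$. This is a subspace of $G_{n_1}$ of dimension $O(K\ell)$ over $\F_p$. Partition $M_{n_1}$ into cosets of $H$, and choose a coset $V$ in which $A':=A\cap V$ has density at least $q^{-r}$.

Let $\mathcal P$ be the space of polynomials of degree at most $k$ on $V$. Then
\[
J:=\dim\mathcal P\le(1+\dim H)^k\ll(K\ell)^k.
\]
Let $Z\subseteq V$ be the common zero set of all members of $\mathcal P$ that vanish on $A'$. We claim that
\begin{equation}\label{closure}
\rho(\phi_x-\theta;G_{n_2})\le pJr\qquad\text{for all }x\in Z.
\end{equation}
Let $x\in Z$. Evaluation at $x$ is a linear functional on $\mathcal P$ which vanishes on the common kernel of the evaluations at points of $A'$. It therefore lies in their span. So there are $x_1,\ldots,x_J\in A'$ and integers $0\le a_i<p$ such that
\[
P(x)=\sum_{i=1}^Ja_iP(x_i)\qquad(P\in\mathcal P).
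\]
For fixed $y_1,\ldots,y_k\in G_{n_2}$, the function
\[
z\longmapsto\partial^k(\phi_z-\theta)(y_1,\ldots,y_k)=\partial^k\phi(zy_1,\ldots,zy_k)-\partial^k\theta(y_1,\ldots,y_k)
\]
belongs to $\mathcal P$, because $\partial^k\phi$ is multilinear over $\F_p$. Hence $\phi_x-\theta$ and $\sum_ia_i(\phi_{x_i}-\theta)$ have the same $k$th derivative. Parts (1) and (2) of Lemma \ref{rho} now give \eqref{closure}.

By Proposition \ref{variety}, $Z$ contains a nonempty set $Y$ defined by at most $C_kr\log_pq$ equations of degree at most $k$. Fix $x_0\in Y$. The conditions
\[
x_0+\xi h\in Y\qquad(\xi\in\Xi)
\]
are polynomial equations in $h\in G_\ell$. Their degrees add up to at most $kKC_kr\log_pq$, and $h=0$ is a solution. The dimension of $G_\ell$ over $\F_p$ is $\ell\log_pq$. If we take $C_1=kKC_k+1$, Warning's theorem provides a nonzero solution $h$.

Finally, apply \eqref{closure} at $x_0+\xi h$ and at $x_0$, and subtract. Since $J\ll_Kr^k$, the proposition follows.
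\end{proof}

\begin{remark}
The restriction to $V$ is essential. On the whole of $M_{n_1}$ we would have $J\asymp n_1^k$, and \eqref{closure} would be weaker than the trivial bound $n_2$ when $n_1\asymp n_2$. The factor $J$ is also the only obstacle to a power saving in our proof of Theorem \ref{mobius}.
\end{remark}

\section{The long scale}\label{sec:long}

We now use the pattern to recover information about $\phi$ on all of $G_{n_1+n_2}$. The first step removes the base point. Define
\[
\lambda_\omega:=\sum_{i=0}^k\omega_it^i\quad\bigl(\omega\in\{0,1\}^{k+1}\bigr),
\qquad
Q:=\prod_{\omega\ne0}\lambda_\omega .
\]
Then $Q\ne0$ and $\deg Q\le k2^{k+1}$.

\begin{lem}\label{basepoint}
For every phase $\phi$ on $\cO$, all $x_0,z\in\cO$ and every $j\ge k$,
\[
\rho(\phi_{Qz};G_{j-k})\le\sum_{\omega\ne0}\rho\bigl(\phi_{x_0+zQ/\lambda_\omega}-\phi_{x_0};G_j\bigr).
\]
\end{lem}

\begin{proof}
Apply \eqref{cube} with the directions $h_i=t^ix_0y$, first at the point $Qzy$ and then at $0$. Subtracting gives
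\[
\sum_{\omega\in\{0,1\}^{k+1}}(-1)^{|\omega|}\bigl(\phi(Qzy+\lambda_\omega x_0y)-\phi(\lambda_\omega x_0y)\bigr)=0.
\]
The term $\omega=0$ is $\phi_{Qz}(y)-\phi(0)$. For $\omega\ne0$, the bracket equals
\[
\bigl(\phi_{x_0+zQ/\lambda_\omega}-\phi_{x_0}\bigr)(\lambda_\omega y).
\]
Multiplication by $\lambda_\omega$ maps $G_{j-k}$ linearly into $G_j$. The lemma follows from parts (1)--(3) of Lemma \ref{rho}.
\end{proof}

The second step trades an irreducible factor for a longer range.

\begin{lem}\label{glue}
Let $\varpi_0,\ldots,\varpi_k$ be distinct monic irreducibles of the same degree $u$, and let $j\ge ku$. Then every phase $\phi$ on $\cO$ satisfies
\[
\rho(\phi;G_{j+u})\le2^{k+1}\max_{0\le i\le k}\rho(\phi_{\varpi_i};G_j).
\]
\end{lem}

\begin{proof}
Put $P=\varpi_0\cdots\varpi_k$. By the Chinese remainder theorem,
\[
G_{j+u}=PG_{j-ku}\oplus\bigoplus_{i=0}^k\frac P{\varpi_i}G_u .
\]
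Write $f=f_*+f_0+\cdots+f_k$ accordingly. Apply \eqref{cube} at the point $f_*$ with the directions $f_0,\ldots,f_k$. This expresses $\phi(f)$ as a signed sum of the values $\phi(f_*+\sum_i\omega_if_i)$ with $\omega\ne(1,\ldots,1)$.

For each such $\omega$, fix an index $i$ with $\omega_i=0$. Then $\varpi_i$ divides the argument, so the value equals $\phi_{\varpi_i}(S_\omega f)$ for a linear map $S_\omega:G_{j+u}\to G_j$. Now apply parts (2) and (3) of Lemma \ref{rho}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $K=2^{k+1}(k+1)^{2k}$, and let $\ell=\lceil C_1r\rceil$ be as in Proposition \ref{pattern}. Set
\[
u:=\Bigl\lfloor\frac{n_1-\ell-\deg Q}{2k}\Bigr\rfloor .
\]
Take $C_0$ so large that $n_1\ge2k$, that $u\ge1$, and that there are $k+1$ distinct monic irreducibles $\varpi_0,\ldots,\varpi_k$ of degree $u$. Note that
\begin{equation}\label{room}
ku\le n_1/2\le n_2-k.
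\end{equation}
For $0\le j\le2k$, let $\mathcal Q_j$ be the set of products of $j$ of these irreducibles, with repetition allowed. Define
\[
\Xi:=\bigl\{\Pi Q/\lambda_\omega:\ \Pi\in\mathcal Q_{2k},\ \omega\ne0\bigr\}.
\]
This set has at most $K$ elements, each of degree at most $2ku+\deg Q\le n_1-\ell$. So Proposition \ref{pattern} applies, and gives $x_0$ and a nonzero $h\in G_\ell$. Lemma \ref{basepoint} with $z=h\Pi$ shows that
\[
\rho(\phi_{Qh\Pi};G_{n_2-k})\ll r^{k+1}\qquad(\Pi\in\mathcal Q_{2k}).
\]

We claim that, for $j=2k,2k-1,\ldots,0$,
\[
\rho\bigl(\phi_{Qh\Pi};G_{n_2-k+(2k-j)u}\bigr)\ll r^{k+1}\qquad(\Pi\in\mathcal Q_j).
\]
We have just proved this for $j=2k$. To pass from $j$ to $j-1$, apply Lemma \ref{glue} to the phase $\phi_{Qh\Pi}$ with $\Pi\in\mathcal Q_{j-1}$. This is permitted by \eqref{room}. There are $2k$ steps, and each multiplies the implied constant by $2^{k+1}$.

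At $j=0$ we find that $\rho(\phi;V')\ll r^{k+1}$, where
\[
V':=Qh\,G_{n_2-k+2ku}.
\]
By the choice of $u$, the space $V'$ lies in $G_{n_1+n_2}$. Since $Qh\ne0$, its codimension over $\F_q$ is
\[
n_1+k-2ku\le\ell+\deg Q+3k\ll r.
\]
Lemma \ref{rho}(4) completes the proof.
\end{proof}

\appendix

\section{A Goldston--Y\i ld\i r\i m type estimate}\label{app:sieve}

This appendix contains the function-field form of \cite[Theorem D.3]{GT10}; compare \cite{Le}. We include the proof because we need uniformity in the constant terms.

\begin{prop}\label{GY}
Fix $m_0\ge1$, $a\in\{1,2\}$, and a smooth function $\chi:\R\to\R$ supported in $[-1,1]$. Put $R=N/(4m_0)$ and
\[
\sigma_b(f):=\delta_WR\Bigl(\sum_{d\mid Wf+b}\mu(d)\chi(\deg d/R)\Bigr)^a .
\]
Let $\kappa_1=-\chi'(0)$ and $\kappa_2=\int_0^\infty\chi'(u)^2\,du$. For every fixed system $L_1,\ldots,L_m$ of finite complexity with $m\le m_0$, every fixed $B\ge0$, and all $c_i\in\cO$,
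\[
\E_{x\in G_{N-B}^D}\ \prod_{i=1}^m\sigma_{b_i}(L_i(x)+c_i)=\kappa_a^m+o(1).
\]
\end{prop}

\begin{proof}
Expand the product as a sum over squarefree $d_{ij}$, where $i\le m$ and $j\le a$. Their least common multiple has degree at most $2m_0R=N/2$. So $x$ is exactly equidistributed modulo it when $N\ge2B$.

By the Chinese remainder theorem, the density of $x$ satisfying the divisibility conditions is $\prod_\varpi\alpha_\varpi(I_\varpi)$. Here $I_\varpi$ is the set of $i$ such that $\varpi$ divides some $d_{ij}$, and $\alpha_\varpi(I)$ is the density of $x\in(\cO/\varpi)^D$ with
\[
\varpi\mid W(L_i(x)+c_i)+b_i\qquad(i\in I).
\]
If $\deg\varpi\le w$, then $\alpha_\varpi(I)=0$ for $I\ne\emptyset$. Suppose that $\deg\varpi>w$ and that $w$ is large. Then the $L_i$ have finite complexity modulo $\varpi$. Hence $\alpha_\varpi(I)=|\varpi|^{-1}$ when $\#I=1$, and $\alpha_\varpi(I)\le|\varpi|^{-2}$ when $\#I\ge2$.

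By Fourier inversion, $\chi(u)=\int_\R g(\xi)e^{-(1+\sqrt{-1}\,\xi)u}\,d\xi$ for a Schwartz function $g$. Put $s_{ij}=1+\sqrt{-1}\,\xi_{ij}$ and $z_{ij}=e^{-s_{ij}/R}$. Since $|z_{ij}|=e^{-1/R}<1$, the sum over the $d_{ij}$ converges absolutely. The average in the statement therefore equals
\[
(\delta_WR)^m\int\prod_{i,j}g(\xi_{ij})\prod_{\deg\varpi>w}E_\varpi\,d\xi,
\]
where
\[
E_\varpi=1+\frac1{|\varpi|}\sum_{i=1}^m\Bigl(\prod_{j=1}^a\bigl(1-z_{ij}^{\deg\varpi}\bigr)-1\Bigr)+O(|\varpi|^{-2}).
\]
Let $Z_\varpi(z)=1-z^{\deg\varpi}/|\varpi|$. The Euler product for the zeta function of $\cO$ gives $\prod_\varpi Z_\varpi(z)=1-z$ for $|z|<1$. Write $Z^w(z)=\prod_{\deg\varpi>w}Z_\varpi(z)$. Comparing Euler factors, we obtain
\[
(\delta_WR)^m\prod_{\deg\varpi>w}E_\varpi=(1+O(q^{-w}))\prod_{i=1}^m\mathcal K_i,
\qquad
\mathcal K_i:=\begin{cases}
\delta_WR\,Z^w(z_{i1})&(a=1),\\[2pt]
\delta_WR\,\dfrac{Z^w(z_{i1})Z^w(z_{i2})}{Z^w(z_{i1}z_{i2})}&(a=2).
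\end{cases}
\]

Fix $w$ and let $N\to\infty$. Then $\delta_WR\,Z^w(e^{-s/R})\to s$ whenever $\operatorname{Re}s>0$. So $\mathcal K_i$ tends to $s_{i1}$ when $a=1$, and to $s_{i1}s_{i2}/(s_{i1}+s_{i2})$ when $a=2$. Moreover $|\mathcal K_i|\ll_w\prod_j|s_{ij}|$, because $R|1-z_{ij}|\le|s_{ij}|$ and $R|1-z_{i1}z_{i2}|\gg1$.

We may thus apply dominated convergence to $\mathcal K_i$ and to $|\mathcal K_i|$. The limits do not depend on $w$, so the error term contributes $O(q^{-w})$. For the main term, write $s=1+\sqrt{-1}\,\xi$ and $s'=1+\sqrt{-1}\,\xi'$. Then
\[
\int g(\xi)s\,d\xi=-\chi'(0),\qquad
\iint g(\xi)g(\xi')\frac{ss'}{s+s'}\,d\xi\,d\xi'=\int_0^\infty\chi'(u)^2\,du,
\]
where the second identity follows from $(s+s')^{-1}=\int_0^\infty e^{-(s+s')u}\,du$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{majorant}]
Take $a=2$ and a function $\chi$ with $\chi(0)=1$, so that $\kappa_2>0$. Put
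\[
\nu_b:=\frac12+\frac{\sigma_b}{2\kappa_2}.
\]
Part (2) follows by expanding the product and applying Proposition \ref{GY} to each subsystem. For part (1), suppose that $Wf+b$ is irreducible of degree greater than $N/2$. Then only $d=1$ contributes to the divisor sum, so $\sigma_b(f)=\delta_WR$. On the other hand, $\Lambda_b(f)\le2\delta_WN=8m_0\delta_WR$.
\end{proof}

\section{Dense varieties}\label{app:variety}

\begin{proof}[Proof of Proposition \ref{variety}]
Choose an origin in $V$. Write $Z=F^{-1}(0)$, where $F:V\to\F_p^M$ has coordinates of degree at most $k$. We use induction on $k$. If $k=0$, then $Z=V$ and no equations are needed.

Let $k\ge1$, and put
\[
\delta:=p^{-r},\qquad s_0:=3C_{k-1}r,\qquad \epsilon:=2^{-k-2}\,\delta^2\,p^{-2^{k+1}ks_0}.
\]
Then $\log_p(1/\epsilon)\ll_kr$. Call a value of $F$ \emph{popular} if its preimage has density at least $\epsilon$. There are at most $1/\epsilon$ popular values. For $z\in V$ define
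\[
A_z:=A\cap(A-z),\qquad E_z:=\{x\in V:\ F(x+z)=F(x)\text{ and $F(x)$ is not popular}\}.
\]
We have $\E_z\dens A_z\ge\delta^2$ and $\E_z\dens E_z\le\epsilon$. Hence there is a $z$ with
\[
\dens A_z-\frac{\delta^2}{2\epsilon}\dens E_z\ge\frac{\delta^2}2 .
\]
For this $z$ we have $\dens A_z\ge p^{-3r}$ and $\dens E_z\le2\epsilon/\delta^2$.

The map $x\mapsto F(x+z)-F(x)$ has degree at most $k-1$ and vanishes on $A_z$. By the induction hypothesis, it vanishes on a set $Y'$ which meets $A_z$ and is defined by at most $s_0$ equations of degree at most $k-1$. In particular, $F$ takes a popular value at every point of $Y'\setminus E_z$.

We show next that $F$ takes few values on $Y'$. Let $x\in Y'$, and choose $h=(h_0,\ldots,h_k)\in V^{k+1}$ uniformly at random. The conditions $x+\omega\cdot h\in Y'$, for $\omega\in\{0,1\}^{k+1}$, are at most $2^{k+1}s_0$ equations of degree at most $k$, and $h=0$ satisfies them. By Warning's theorem they hold with probability at least $p^{-2^{k+1}ks_0}$.

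For each $\omega\ne0$, the point $x+\omega\cdot h$ is uniformly distributed on $V$. So the probability that one of these points lies in $E_z$ is at most
\[
(2^{k+1}-1)\frac{2\epsilon}{\delta^2}<p^{-2^{k+1}ks_0}.
\]
There is therefore an $h$ for which all the points $x+\omega\cdot h$ with $\omega\ne0$ lie in $Y'\setminus E_z$. The identity \eqref{cube} for $F$ now expresses $F(x)$ as a sum of $2^{k+1}-1$ popular values with fixed signs. Consequently
\[
\#F(Y')\le\epsilon^{-2^{k+1}}.
\]

Put $s_1=\lfloor2^{k+1}\log_p(1/\epsilon)\rfloor+1$, and choose linear functionals $\xi_1,\ldots,\xi_{s_1}$ on $\F_p^M$ independently and uniformly at random. A given nonzero vector lies in all their kernels with probability $p^{-s_1}$, and $p^{-s_1}\#F(Y')<1$. So for some choice, no nonzero element of $F(Y')$ lies in all the kernels.

Adjoin the equations $\xi_i\circ F=0$ to those defining $Y'$. The resulting zero set is exactly $Y'\cap Z$. It is contained in $Z$, it meets $A$, and it is defined by at most $s_0+s_1\ll_kr$ equations of degree at most $k$.
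\end{proof}

\end{document}
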